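# Model-Free Feature Screening Below the Matrix Multiplication Barrier

Claude

*Autonomous unpublished manuscript*

## Abstract

Marginal screening misses predictors that affect the response only jointly. Finding $s$ such predictors among $p$ by exhaustive search costs $p^s$ operations. Since 2012 the best known cost has been about $p^{\omega s/3}$, even for the parity model with independent predictors, where $\omega$ is the exponent of matrix multiplication. We show that $\omega/3$ is not the optimal exponent, whatever the value of $\omega$. We give a model-free procedure that has the sure screening property, needs no marginal signal, allows dependent predictors and multivariate responses, and runs in time $p^{(\omega/3-1/6600)s+O(1)}$. For fixed sparsity and signal strength it uses $O(\log p)$ observations and keeps a bounded number of predictors. The main step is an exact algorithm for a sum in which every variable on one side interacts with every variable on the other. It also counts the $k$-cliques of an $N$-vertex graph in time $N^{(\omega/3-1/4950)k+O(1)}$, which refutes the $k$-Clique Hypothesis. The gain is small and the constants are very large, so the results concern computational limits rather than practice.

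**Key words:** Clique counting, distance correlation, interaction, matrix multiplication, sparse parity, sure screening property.

## 1. INTRODUCTION

Fan and Lv (2008) introduced sure independence screening to cut a very large set of predictors down to a manageable one. Li, Zhong and Zhu (2012) removed the need for a regression model by ranking predictors by their distance correlation with the response. Their theory requires every active predictor to be marginally dependent on the response, and they left the treatment of the remaining active predictors as an open problem. Later methods include iterative screening (Zhong and Zhu, 2015), screening of squared variables (Kong, Li, Fan and Lv, 2017) and forward selection by conditional dependence (Azadkia and Chatterjee, 2021; Huang, Deb and Sen, 2022). They all rely on the active predictors becoming visible one at a time.

Without such an assumption the obstacle is computation. Suppose that the predictors are independent random signs and that the response is the product of $s$ of them, flipped with a fixed probability. A sample of size $O(s\log p)$ identifies the active set, yet any $s-1$ predictors are independent of the response. Procedures that work through statistical queries need order $p^s$ queries here (Joshi, Misiakiewicz and Srebro, 2024). Under exponential hardness of learning with errors, no method learns functions of $s$ binary predictors in polynomial time once $s$ grows slightly faster than $\log\log p$ (Vardi, 2026). The natural question is therefore how small the exponent of $p$ can be.

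Valiant (2015), in work first presented in 2012, solved the parity model in time $p^{(\omega/3+o(1))s}$. His method was refined by Karppa, Kaski and Kohonen (2018), Alman (2019) and Alman and Zhang (2023). To our knowledge, the ratio of the exponent to $s$ has since fallen only through better bounds on $\omega$, most recently $\omega\le 9/4$ (OpenAI, 2026). The same ratio $\omega/3$ governs the algorithm of Nešetřil and Poljak (1985) for finding a $k$-clique. Its optimality there is known as the $k$-Clique Hypothesis, and it underlies many conditional lower bounds (Abboud, Backurs and Vassilevska Williams, 2018).

In this paper we go below $\omega/3$ for all of these problems. Matrix multiplication is used as a black box, so the improvement survives any future progress on $\omega$. The screening procedure assumes no form for the regression, and its only signal condition is that each active predictor carries information that the others do not.

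The method writes one large sum as a signed combination of rewired sums, each of which is cheap under a different arrangement of its factors. This principle is not ours. Signed sums of networks appear in the recent subexponential algorithm for 3-SAT due to Anthropic, which we know through the account of Majdoddin (2026). Related ideas are the aggregation of Pan (1978) and the composition formulas of Hrubeš (2024). Alman, Li, Pant, Pratt and Williams (2026) recently improved on exhaustive search for hypercliques. Our contribution is to make the principle work for dense interactions, and against a competitor that already uses optimal matrix multiplication. Two successive rewirings detach some bits from enough factors that they can be summed out in advance. The passage from this algorithm to screening adapts Valiant's amplification and a standard boosting argument (Trevisan, Tulsiani and Vadhan, 2009).

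Section 2 describes the procedure and states the theorems. Section 3 works out the parity and clique problems, and Section 4 discusses limitations. The proofs are in the Appendix.

## 2. SCREENING FOR JOINT EFFECTS

### 2.1. Some Preliminaries

Let $\mathbf x=(X_1,\ldots,X_p)$ be the predictors and $\mathbf y\in\mathbb R^q$ the response, with $q$ fixed. We observe $n$ independent copies of $(\mathbf x,\mathbf y)$ and write $E_n$ for the sample mean. The conditional law $F(\cdot\mid\mathbf x)$ of $\mathbf y$ depends only on $\mathbf x_{\mathcal D}$, where the active set $\mathcal D$ has at most $s$ elements. The range of each predictor is divided in advance into at most $B\ge2$ bins, and $Z_k$ denotes the bin of $X_k$. A predictor may itself be a group of variables.

Let $\mathbf x_{-k}$ be $\mathbf x$ without $X_k$, and let $\mu$ be the standard normal law on $\mathbb R^q$. We measure the contribution of $X_k$ by
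$$
\Delta_k=\int E\left|E(e^{\mathrm i\,\mathbf t^{\rm T}\mathbf y}\mid\mathbf x)-E(e^{\mathrm i\,\mathbf t^{\rm T}\mathbf y}\mid\mathbf x_{-k})\right|^2\mu(d\mathbf t).
$$
Like the distance covariance, this is a weighted distance between characteristic functions. It vanishes exactly when $\mathbf y$ and $X_k$ are independent given $\mathbf x_{-k}$. It is the numerator of the kernel partial correlation of Huang, Deb and Sen (2022) for the Gaussian kernel.

Time is counted in arithmetic operations, evaluations of elementary functions and table look-ups. Two $N\times N$ matrices can be multiplied in time $N^{\omega+o(1)}$, and $\omega$ is the same over $\mathbb Q$ and $\mathbb C$ (Bürgisser, Clausen and Shokrollahi, 1997, Chapter 15). The proofs use only $2\le\omega\le3$. Throughout, $C$ denotes an absolute constant that may change from line to line, $0<\varepsilon<1/2$ is a failure probability, and
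$$
\theta(s)=\left(11\omega-\frac1{200}\right)\left\lceil \frac s{33}\right\rceil=\left(\frac\omega3-\frac1{6600}\right)s+O(1).
$$

### 2.2. A Joint Screening Procedure

The procedure repeatedly looks for a product of features that is correlated with a residual. Let $f_1\equiv1,f_2,\ldots,f_P$ and $r$ be variables with values in $[-1,1]$, observed on the $n$ sample points. For a list $S$ of indices, possibly with repetitions, put
$$
f_S=\prod_{j\in S}f_j,\qquad c(S)=E_n(rf_S).
$$

**Proposition 1.** *Let $0<\rho\le1/2$ and $\tau=\rho^{100000}$. There is a randomized search that returns either nothing or a list $S$ of at most $s+32$ indices with $|c(S)|\ge\tau$. If some list of at most $s$ indices has $|c(S)|\ge\rho$, it returns a list with probability at least $1-\varepsilon$. Its running time is at most $Csn\{P^{\theta(s)}+\rho^{-C}\}\log(1/\varepsilon)$.*

For screening, the features are the constant and the indicators $\mathbf 1(Z_k=z)$, so that $P\le pB+1$. Given a signal level $0<\delta\le1$, set
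$$
\rho=\frac{\delta}{50B^s},\qquad \tau=\rho^{100000},\qquad J=\left\lceil\frac2\delta\log\frac{4s}{\varepsilon}\right\rceil .
$$
Draw $J$ independent frequencies $\mathbf t$ from $\mu$. They give $2J$ working responses $W$, namely $\cos(\mathbf t^{\rm T}\mathbf y)$ and $\sin(\mathbf t^{\rm T}\mathbf y)$. For each $W$, start from the function $g=0$ and repeat the following steps.

1. If $|E_n\{(W-g)g\}|\ge\tau$, put $\psi=g$ and go to Step 3.
2. Run the search with $r=(W-g)/2$ and failure probability $\varepsilon/\{8J(\tau^{-2}+1)\}$. Stop if it returns nothing. If it returns $S$, put $\psi=f_S$.
3. Replace $g$ by $g\pm\tau\psi$, taking the sign of $E_n\{(W-g)\psi\}$, and truncate the result to $[-1,1]$.

The screened set $\widehat{\mathcal D}$ consists of the predictors that occur in some returned list.

### 2.3. Theoretical Properties

We impose two conditions.

**(C1)** There is a family of laws $K(\cdot\mid Z_{\mathcal D})$ whose expected total variation distance from $F(\cdot\mid\mathbf x)$ is at most $\delta/32$.

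**(C2)** $\min_{k\in\mathcal D}\Delta_k\ge\delta$.

Condition (C1) says that the bins are fine enough. It holds automatically for categorical predictors with at most $B$ levels. For predictors in $[0,1]$, it holds with equal bins and $B\ge(32L/\delta)^{1/\nu}$ if $F(\cdot\mid\mathbf x)$ is $\nu$-Hölder in total variation, with constant $L$ for the maximum norm. Condition (C2) is a quantitative form of being active. It allows every proper subset of $\mathbf x_{\mathcal D}$ to be independent of the response. No moment condition is needed, and the joint law of the predictors is otherwise unrestricted.

**Theorem 1.** *Let $M=(B^s/\delta)^C$. Under (C1) and (C2), if $n\ge M\log(p/\varepsilon)$, then*
$$
\Pr(\mathcal D\subseteq\widehat{\mathcal D})\ge1-\varepsilon .
$$
*The screened set has at most $M\log(1/\varepsilon)$ elements, and the running time is at most*
$$
M\,n\,p^{\theta(s)}\log^2(1/\varepsilon).
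$$

For fixed $s$, $B$ and $\delta$, the dimension may thus grow exponentially in $n$. We have $\theta(s)<\omega s/3$ for every multiple of 33 and for all sufficiently large $s$. With $\omega\le9/4$, the limit of $\theta(s)/s$ is below $0.7499$.

The saving comes from the next theorem. Fix an integer $\ell$ and call a string of $\ell$ bits a *word*. Let $a=(a_0,a_1,a_2,a_3)$, where $a_0$ consists of 1650 words and $a_1,a_2,a_3$ of 150 words each. Let $b=(b_1,\ldots,b_{2850})$ consist of single words. Given arbitrary real tables $w(b)$ and $h_{ij}(a_i,b_j)$, define
$$
u(a)=\sum_b w(b)\prod_{i=0}^3\prod_{j=1}^{2850}h_{ij}(a_i,b_j). \tag{2.1}
$$
There are 4950 words in all. Dividing them into three equal classes and multiplying matrices gives all values of $u$ in time $2^{\{1650\omega+o(1)\}\ell}$. This is the computation behind the exponent $\omega/3$.

**Theorem 2.** *All values of $u$ can be computed exactly in time $2^{\{1650\omega-(\omega-1)+o(1)\}\ell}$ as $\ell\to\infty$.*

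To see the idea, split the factors into a left and a right group, and let a group of permutations act on some of the bits read on the right. The total of all the permuted sums is cheaper than the original sum, because only orbits need to be passed between the two sides. We must then subtract the terms of the nonidentity permutations. In those terms some bits no longer meet certain factors. After a second application, enough bits can be summed out to pay for the number of terms.

## 3. EXAMPLES

The constants make simulation uninformative, so we give two consequences for standard problems instead.

**Example 1 (parity with noise).** Let the $X_k$ be independent random signs. Let $Y$ be $\prod_{k\in\mathcal D}X_k$, flipped independently with probability $\eta<1/2$. Apply Proposition 1 with features $1,X_1,\ldots,X_p$, with $r=Y$ and $\rho=(1-2\eta)/2$. A product of features has population correlation $2\rho$ with $Y$ if it equals the true parity, and zero otherwise.

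By Hoeffding's inequality, $n\ge Cs\tau^{-2}\log(p/\varepsilon)$ observations put every $c(S)$ with at most $s+32$ indices strictly within $\tau$ of its mean, with probability at least $1-\varepsilon$. On that event, the predictors that occur an odd number of times in any returned list form exactly $\mathcal D$. For fixed $s$, $\eta$ and $\varepsilon$, the active set is therefore recovered in time $O(p^{\theta(s)}\log p)$. This improves the exponent of Valiant (2015) at every constant noise rate.

**Example 2 (cliques).** Consider a graph on $N$ vertices and let $k=4950k'$ be fixed. Take $\ell=\lceil k'\log_2N\rceil$ and let each word encode a list of $k'$ vertices. Let $v(a)$ and $w(b)$ indicate that $a$ and $b$, respectively, are valid encodings of distinct, pairwise adjacent vertices. Let $h_{ij}$ indicate that every vertex in $a_i$ is adjacent to every vertex in $b_j$. Then $\sum_av(a)u(a)$ is $k!$ times the number of $k$-cliques. By Theorem 2 this number is found in time
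$$
N^{\omega k/3-(\omega-1)k/4950+o(1)} .
$$

Recursive matrix multiplication has fixed rational coefficients and depth $O(\ell)$, so all numbers involved have $O(\log N)$ bits and the bound also holds for bit operations. For general $k$, enumerating $k\bmod 4950$ vertices first adds $O(1)$ to the exponent. Since $\omega-1\ge1$, the $k$-Clique Hypothesis is false for every possible value of $\omega$.

## 4. DISCUSSION

Active predictors with no marginal effect can be screened, without a model, polynomially faster than the reduction to matrix multiplication permits. The same algorithm shows that the exponent $\omega/3$ is optimal for neither sparse parity nor clique counting.

The result has clear limits. The improvement is numerically small, and we have not optimized it. It begins at $s=33$ and gives nothing for pairwise interactions, where the best exponent we know remains $2\omega/3$. The constant $C$ in Theorem 1 is far too large for data analysis. We also do not know whether time $p^{o(s)}$ is possible. Our rewiring cannot simply be iterated, because the sum over orbits no longer has the product form (2.1). Whether some variant preserves enough of that form seems to us the main open question.

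## APPENDIX

### Appendix A: Some Lemmas

We use Hoeffding's inequality in the following form. A sum of $m$ independent variables with values in $[-A,A]$ deviates from its mean by at least $\lambda A\sqrt m$ with probability at most $2e^{-\lambda^2/2}$.

**Lemma 1** (Baur and Strassen, 1983). *If a polynomial is computed by $T$ additions, subtractions and multiplications, then one reverse pass through the computation gives all its first partial derivatives in $O(T)$ further operations.*

The next lemma is the Gilbert–Varshamov bound for the two sets of parameters that we need.

**Lemma 2.** *In time $2^{\{152+o(1)\}\ell}$ one can construct binary linear codes $\mathcal C_1$ and $\mathcal C_2$ with the following parameters.*

| Code | Length | Dimension | Minimum weight at least |
|---|---|---|---|
| $\mathcal C_1$ | $150\ell$ | $2\ell$ | $60\ell$ |
| $\mathcal C_2$ | $60\ell$ | $6\ell$ | $18\ell$ |

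*Proof.* Add basis vectors one at a time, each at distance at least the required weight from the current span. Such a vector exists as long as the corresponding Hamming balls around the span do not cover the space. With $H$ the binary entropy, this is guaranteed by $150H(0.4)<146<150-2$ and $60H(0.3)<53<60-6$. Exhaustive search finds the vector within the stated time. ∎

For $0\le d\le9$ write
$$
\kappa(d)=d+(1650-d)\omega .
$$
Since $\omega\ge2$, we have $\kappa(d)\ge3300-d\ge3291$.

**Lemma 3.** *Let $\alpha$ take $2^{1650\ell}$ values, and let $\beta$ and $\gamma$ each take at most $2\cdot2^{(1650-d)\ell}$ values. Suppose we are given a bounded number of tabulated functions, each depending on at most two of $\alpha,\beta,\gamma$. Then the sum of their product over $(\alpha,\beta,\gamma)$ can be computed in time $2^{\{\kappa(d)+o(1)\}\ell}$.*

*Proof.* Collect the functions into three matrices, indexed by $(\alpha,\beta)$, $(\beta,\gamma)$ and $(\alpha,\gamma)$. Each has $O(2^{(3300-d)\ell})$ entries. Multiply the first two by means of $O(2^{d\ell})$ square products of order $2^{(1650-d)\ell}$, and take the entrywise inner product with the third. ∎

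### Appendix B: Proof of Theorem 2

Introduce indeterminates $v(a)$ and consider
$$
\sum_{a,b}v(a)\,w(b)\prod_{i,j}h_{ij}(a_i,b_j). \tag{B.1}
$$
Its derivative with respect to $v(a)$ is $u(a)$. By Lemma 1 it suffices to compute (B.1) in time $2^{\{\kappa(1)+o(1)\}\ell}$, with no branching on the values of $v$. Note that $\kappa(1)=1650\omega-(\omega-1)$.

**Notation.** Put $c_1=(b_1,\ldots,b_{150})$ and $c_2=(b_{151},\ldots,b_{300})$. Divide the set $V$ of the other 2550 words of $b$ into $V_1,V_2,V_3$, with 850 words each. We write $j\in V_m$ when $b_j$ belongs to $V_m$. Let
$$
y=(a_1,a_2,c_1,c_2),
$$
which has 600 words. The remaining words, those of $a_0$, $a_3$ and $V$, are called *ordinary*.

The factors $h_{0j}$ and $h_{3j}$ with $j\in V$ do not read $y$, and we call them *plain*. All other factors, including $v$ and $w$, are *special*. A *network* is any sum obtained from (B.1) by permuting the bits of $y$ separately in each special factor. The ordinary words read by a factor never change. We use the same symbol for a network and its value, and write $\mathcal N$ for (B.1) itself.

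For $m=1,2$, the *$m$th split* assigns the special factors to two sides as follows.

| Factor | First split | Second split |
|---|---|---|
| $v$ | left | left |
| $w$ | right | right |
| $h_{ij}$ with $j\le300$ | left | left |
| $h_{1j},h_{2j}$ with $j\in V_1$ | left | right |
| $h_{1j}$ with $j\in V_2$ | right | left |
| $h_{2j}$ with $j\in V_2$ | right | right |
| $h_{1j},h_{2j}$ with $j\in V_3$ | right | right |

In the $m$th split, the ordinary words read on the left lie in $a_0,a_3,V_m$, and those read on the right lie in $V$. Given a split, a network $\mathcal M$ and a permutation $\pi$ of the bits of $y$, let $\mathcal M^\pi$ be the network in which the right factors read $\pi y$ in place of $y$.

**Lemma 4.** *Fix a network $\mathcal M$, the $m$th split, and $d\in\{1,3\}$. Let $G$ be a group of $2^{2d\ell}$ permutations of the bits of $y$. Suppose that each nonidentity element is a product of at least $2d\ell$ disjoint transpositions. Then $\sum_{\pi\in G}\mathcal M^\pi$ can be computed in time $2^{\{\kappa(d)+o(1)\}\ell}$.*

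*Proof.* Let $L(a_0,a_3,V_m,y)$, $R(V,y)$ and $\Pi(a_0,a_3,V)$ be the products of the left, right and plain factors. Let $O$ run over the orbits of $G$ on the values of $y$. As $\pi$ runs over $G$, the point $\pi y$ visits each element of the orbit $O$ of $y$ exactly $|G|/|O|$ times. Hence
$$
\sum_{\pi\in G}\mathcal M^\pi=\sum_{a_0,a_3,V}\ \sum_O\ \Pi\cdot\frac{|G|}{|O|}\Big(\sum_{y\in O}L\Big)\Big(\sum_{y\in O}R\Big). \tag{B.2}
$$

The function $L$ reads $1650+150+850+600=3250$ words, and $R$ reads $2550+600=3150$. The orbits and the two inner sums can therefore be tabulated in time $2^{\{3250+o(1)\}\ell}$, which is within the bound.

A nonidentity element of $G$ fixes at most a fraction $2^{-2d\ell}$ of the values of $y$. By Burnside's lemma, the number of orbits is at most
$$
\frac{2^{600\ell}}{|G|}\left(1+|G|\,2^{-2d\ell}\right)=2\cdot2^{(600-2d)\ell}.
$$

Let $\alpha=a_0$, let $\gamma$ consist of $1650-d$ of the 1700 words of $V\setminus V_m$, and let $\beta=(O,a_3,V\setminus\gamma)$. Since
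$$
(600-2d)+150+(900+d)=1650-d,
$$
the index $\beta$ takes at most $2\cdot2^{(1650-d)\ell}$ values. In (B.2), the sum of $L$ depends only on $(\alpha,\beta)$. The sum of $R$, the weight $|G|/|O|$ and the factors $h_{3j}$ in $\Pi$ depend only on $(\beta,\gamma)$. Each $h_{0j}$ in $\Pi$ depends on $(\alpha,\beta)$ or on $(\alpha,\gamma)$. Lemma 3 applies. ∎

**First rewiring.** Use the first split. For $e\in\mathcal C_1$, let $\pi_e$ exchange the $t$th bit of $a_i$ with the $t$th bit of $c_i$, for $i=1,2$ and every $t$ in the support of $e$. By linearity of the code these permutations form a group, which satisfies the hypothesis of Lemma 4 with $d=1$. Writing $\mathcal N_e=\mathcal N^{\pi_e}$, we have
$$
\mathcal N=\sum_{e\in\mathcal C_1}\mathcal N_e-\sum_{e\ne0}\mathcal N_e, \tag{B.3}
$$
and Lemma 4 computes the first sum.

Fix $e\ne0$ and choose $60\ell$ positions in its support. Let $D_i$ be the list of bits of $c_i$ in these positions. In $\mathcal N_e$, a bit of $D_i$ can be read only by a left factor that originally read $c_i$, or by a right factor that originally read $a_i$. Now $v$ is on the left and did not read $c_i$, while $w$ is on the right and did not read $a_i$. The special factors with $j\in V_1$ are on the left and did not read $c_i$. Consequently, in $\mathcal N_e$:

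(i) no bit of $D_1$ or $D_2$ is read by $v$, by $w$, or by a factor with $j\in V_1$;

(ii) among the factors with $j\in V_2$, only the $h_{1j}$ read bits of $D_1$, and only the $h_{2j}$ read bits of $D_2$.

**Second rewiring.** Apply the second split to $\mathcal N_e$. For $e'\in\mathcal C_2$, let $\pi'_{e'}$ exchange the $t$th bit of $D_1$ with the $t$th bit of $D_2$, for every $t$ in the support of $e'$. These permutations form a group satisfying the hypothesis of Lemma 4 with $d=3$. Writing $\mathcal N_{e,e'}=(\mathcal N_e)^{\pi'_{e'}}$, we have
$$
\mathcal N_e=\sum_{e'\in\mathcal C_2}\mathcal N_{e,e'}-\sum_{e'\ne0}\mathcal N_{e,e'}, \tag{B.4}
$$
and Lemma 4 again computes the first sum.

Fix $e'\ne0$, and let $E$ consist of $18\ell$ bits of $D_2$ whose positions lie in the support of $e'$. In $\mathcal N_{e,e'}$, a bit of $E$ can be read only by a left factor that read $D_2$ in $\mathcal N_e$, or by a right factor that read $D_1$ in $\mathcal N_e$. Property (i) excludes $v$, $w$ and the factors with $j\in V_1$. For $j\in V_2$, the factor $h_{1j}$ is on the left and $h_{2j}$ is on the right, so property (ii) excludes both. Thus every factor that reads a bit of $E$ has all its ordinary words in $a_0,a_3,V_3$.

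**Summing out the detached bits.** Multiply the factors of $\mathcal N_{e,e'}$ that read a bit of $E$, and sum over $E$. The product involves only $a_0,a_3,V_3$ and $y$, which are 3250 words. So the resulting function $\Psi(a_0,a_3,V_3,y\setminus E)$ can be tabulated in time $2^{\{3250+o(1)\}\ell}$.

Let $\alpha=a_0$, let $\gamma$ consist of 1641 of the 1700 words of $V_1\cup V_2$, and let $\beta=(y\setminus E,a_3,V\setminus\gamma)$. Then $\beta$ has the length of $582+150+909=1641$ words. The functions $\Psi$ and $v$ depend only on $(\alpha,\beta)$, and $w$ depends only on $(\beta,\gamma)$. A remaining factor $h_{ij}$ that reads both $\alpha$ and $\gamma$ is a plain factor $h_{0j}$, and it does not read $\beta$. Lemma 3 with $d=9$ therefore computes $\mathcal N_{e,e'}$ in time $2^{\{\kappa(9)+o(1)\}\ell}$.

**Total cost.** Identities (B.3) and (B.4) express $\mathcal N$ through one sum with cost exponent $\kappa(1)$, fewer than $2^{2\ell}$ sums with exponent $\kappa(3)$, and fewer than $2^{8\ell}$ networks with exponent $\kappa(9)$. Since $\omega\ge2$,
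$$
2+\kappa(3)=\kappa(1)+4-2\omega\le\kappa(1),\qquad 8+\kappa(9)=\kappa(1)+16-8\omega\le\kappa(1).
$$
The total time is $2^{\{\kappa(1)+o(1)\}\ell}$, which proves the theorem. ∎

### Appendix C: Proof of Proposition 1

Let $\sigma=\lceil s/33\rceil$ and $Q=P^\sigma$. Pad lists with the constant feature to length $33\sigma\le s+32$. A list then consists of 33 *blocks*, each taking $Q$ values. Put
$$
\ell=\left\lceil\frac{\log_2Q}{149.99}\right\rceil,\qquad m=\left\lfloor\frac{\ell}{10^5\log_2(1/\rho)}\right\rfloor .
$$
If $m=0$, or if $\ell$ is below an absolute constant, then $Q\le\rho^{-C}$ and exhaustive search meets the time bound. Otherwise
$$
\rho^m\ge2^{-\ell/10^5},\qquad \tau^m\le2^{-\ell/2}. \tag{C.1}
$$

**One trial.** Write a list as $S=(a,z)$, where $a$ holds 14 blocks and $z=(z_1,\ldots,z_{19})$ holds the rest. Encode each block of $a$ in 150 words, with eleven blocks in $a_0$ and one in each of $a_1,a_2,a_3$.

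For every $j\le2850$ and every value of the word $b_j$, draw independently an $m$-tuple of sample points, uniformly with replacement. For a variable $f$, let $f[b_j]$ be the product of its values at those points. Then
$$
\widehat c_j(S)=2^{-\ell}\sum_{b_j}r[b_j]\,f_S[b_j]
$$
is an average of $2^\ell$ independent terms in $[-1,1]$, each with mean $c(S)^m$.

Draw independent random signs $\zeta_i(z_i)$ for $i\le19$ and all values of $z_i$. Set $h_{ij}(a_i,b_j)=f_{a_i}[b_j]$, with value zero when $a_i$ is not a valid encoding, and set
$$
w(b)=2^{-2850\ell}\prod_jr[b_j]\ \prod_{i=1}^{19}\Big\{\sum_{z_i}\zeta_i(z_i)\prod_jf_{z_i}[b_j]\Big\}.
$$
These tables take time $s\,2^{\{3000+o(1)\}\ell}$ to fill. Expanding (2.1) gives, for valid $a$,
$$
u(a)=\sum_z\zeta_1(z_1)\cdots\zeta_{19}(z_{19})\,A(a,z),\qquad A(a,z)=\prod_{j=1}^{2850}\widehat c_j(a,z).
$$

Compute $u$ by Theorem 2 and choose a valid $a$ that maximizes $|u(a)|$. Evaluate $c(a,z)$ for all $Q^{19}$ values of $z$, and return a list with $|c(a,z)|\ge\tau$ if there is one. For $\omega\ge2$ we have the strict inequality
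$$
1649\omega+1<149.99\,(11\omega-1/200).
$$
Also $19<11\omega-1/200$. A trial therefore costs $O(snP^{\theta(s)})$.

**Probability of success.** Suppose that $|c(a^*,z^*)|\ge\rho$, and let $\lambda=110\sqrt\ell$. There are at most $2^{4950\ell}$ lists. By Hoeffding's inequality, outside an event of probability $2^{-\ell}$,
$$
|\widehat c_j(S)-c(S)^m|\le\lambda2^{-\ell/2}\quad\text{for all }S\text{ and }j. \tag{C.2}
$$
Fix tuples for which (C.2) holds. Only the signs remain random.

Call $a$ *empty* if $|c(a,z)|<\tau$ for all $z$. For such $a$, (C.1) and (C.2) give $|A(a,z)|\le(2\lambda2^{-\ell/2})^{2850}$ for all $z$. Sum over $z_{19},\ldots,z_1$ in turn. Each partial sum has $Q$ terms, with signs independent of their coefficients. By Hoeffding's inequality and a union bound over all partial sums, outside an event of probability $2^{-\ell}$ each step multiplies the bound by at most $\lambda\sqrt Q$. Since $Q\le2^{149.99\ell}$, every empty $a$ then satisfies, for large $\ell$,
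$$
|u(a)|\le(2\lambda)^{2869}\,2^{-1425\ell}\,Q^{9.5}\le(2\lambda)^{2869}\,2^{-0.095\ell}<2^{-\ell/20}.
$$

On the other hand, (C.1) and (C.2) give, for large $\ell$,
$$
|A(a^*,z^*)|\ge(\rho^m/2)^{2850}\ge2^{-2850}\,2^{-0.0285\ell}>2^{-\ell/20}.
$$
For any real numbers $x,x'$ and a random sign $\zeta$, we have $|x+\zeta x'|\ge|x'|$ with probability at least $1/2$. Apply this successively to the signs $\zeta_{19}(z_{19}^*),\ldots,\zeta_1(z_1^*)$. It follows that $|u(a^*)|\ge|A(a^*,z^*)|$ with probability at least $2^{-19}$.

Hence, with probability at least $2^{-20}$, the maximizer of $|u|$ is not empty and the trial returns a list. Every returned list has been checked directly. Repeating the trial $\lceil2^{20}\log(1/\varepsilon)\rceil$ times completes the proof. ∎

### Appendix D: Proof of Theorem 1

**Size and time.** At every update, $|W|,|g|,|\psi|\le1$ and $|E_n\{(W-g)\psi\}|\ge\tau$. The update therefore lowers $E_n(W-g)^2$ by at least $2\tau^2-\tau^2=\tau^2$, and truncation cannot increase it. The initial value is at most 1, so there are at most $\tau^{-2}$ updates for each $W$. Thus
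$$
|\widehat{\mathcal D}|\le2J(s+32)\tau^{-2},
$$
and the search is called at most $2J(\tau^{-2}+1)$ times. Since $P\le2pB$ and $\theta(s)\le33s$, we have $P^{\theta(s)}\le B^{66s}p^{\theta(s)}$. The stated bounds on size and time follow from Proposition 1.

**Three events.** Each of the following events fails with probability at most $\varepsilon/4$.

First, every call of the search meets its guarantee. This follows from the failure probability chosen in Step 2.

Second, for each $k\in\mathcal D$ some working response satisfies
$$
E\{E(W\mid\mathbf x)-E(W\mid\mathbf x_{-k})\}^2\ge\delta/4. \tag{D.1}
$$
Indeed, the integrand defining $\Delta_k$ lies in $[0,1]$. By (C2) it is at least $\delta/2$ on a set of frequencies of measure at least $\delta/2$. At such a frequency either the cosine or the sine satisfies (D.1). All $J$ draws miss this set with probability at most $e^{-J\delta/2}\le\varepsilon/(4s)$.

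Third, let $\mathcal G$ be the set of functions obtainable from zero by at most $\tau^{-2}$ updates, with arbitrary signs and lists. This set does not depend on the data, and $|\mathcal G|\le(5P^{s+32})^{\tau^{-2}}$. We require
$$
|(E_n-E)\{(W-g)\psi\}|\le\rho \tag{D.2}
$$
for every working response, every $g\in\mathcal G$, and every $\psi$ that is either $g$ or a product of at most $s$ features. Given the frequencies, each such inequality fails with probability at most $2e^{-n\rho^2/8}$. The union bound is at most $\varepsilon/4$ when $n\ge M\log(p/\varepsilon)$ and $C$ is large enough.

**Sure screening.** Assume that all three events hold. Fix $k\in\mathcal D$ and a working response $W$ satisfying (D.1). Let $g$ be its final fit, and put $\phi=E(W\mid\mathbf x)$.

At termination, $|E_n\{(W-g)g\}|<\tau\le\rho$. Since the search returned nothing, $|E_n\{(W-g)\psi\}|<2\rho$ for every product $\psi$ of at most $s$ features. By (D.2),
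$$
|E\{(\phi-g)g\}|\le2\rho,\qquad |E\{(\phi-g)\psi\}|\le3\rho .
$$

By (C1) there is a function $\widetilde\phi$ of $Z_{\mathcal D}$ with $|\widetilde\phi|\le1$ and $E|\phi-\widetilde\phi|\le\delta/16$. It is a linear combination of at most $B^s$ products of at most $s$ bin indicators, with coefficients in $[-1,1]$. Therefore
$$
\begin{aligned}
E(\phi-g)^2&=E\{(\phi-g)(\phi-\widetilde\phi)\}+E\{(\phi-g)\widetilde\phi\}-E\{(\phi-g)g\}\\
&\le\frac\delta8+3\rho B^s+2\rho\ \le\ \frac\delta8+\frac\delta{10}\ <\ \frac\delta4 .
\end{aligned}
$$

If $k\notin\widehat{\mathcal D}$, then $g$ is a function of $\mathbf x_{-k}$. The best such approximation to $\phi$ in mean square is $E(W\mid\mathbf x_{-k})$, so (D.1) gives $E(\phi-g)^2\ge\delta/4$. This is a contradiction. Hence $\mathcal D\subseteq\widehat{\mathcal D}$ with probability at least $1-\varepsilon$. ∎

## REFERENCES

Abboud, A., Backurs, A. and Vassilevska Williams, V. (2018), "If the current clique algorithms are optimal, so is Valiant's parser," *SIAM Journal on Computing*, **47**, 2527–2555.

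Alman, J. (2019), "An illuminating algorithm for the light bulb problem," *Symposium on Simplicity in Algorithms*.

Alman, J., Li, B., Pant, N., Pratt, K. and Williams, R. (2026), "Finding hypercliques faster than brute force," arXiv:2611.05082.

Alman, J. and Zhang, H. (2023), "Generalizations of matrix multiplication can solve the light bulb problem," *IEEE Symposium on Foundations of Computer Science*.

Azadkia, M. and Chatterjee, S. (2021), "A simple measure of conditional dependence," *Annals of Statistics*, **49**, 3070–3102.

Baur, W. and Strassen, V. (1983), "The complexity of partial derivatives," *Theoretical Computer Science*, **22**, 317–330.

Bürgisser, P., Clausen, M. and Shokrollahi, M. A. (1997), *Algebraic Complexity Theory*, Berlin: Springer.

Fan, J. and Lv, J. (2008), "Sure independence screening for ultrahigh dimensional feature space," *Journal of the Royal Statistical Society, Series B*, **70**, 849–911.

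Hrubeš, P. (2024), "A subquadratic upper bound on sum-of-squares composition formulas," *Computational Complexity Conference*.

Huang, Z., Deb, N. and Sen, B. (2022), "Kernel partial correlation coefficient: a measure of conditional dependence," *Journal of Machine Learning Research*, **23**.

Joshi, N., Misiakiewicz, T. and Srebro, N. (2024), "On the complexity of learning sparse functions with statistical and gradient queries," arXiv:2407.05622.

Karppa, M., Kaski, P. and Kohonen, J. (2018), "A faster subquadratic algorithm for finding outlier correlations," *ACM Transactions on Algorithms*, **14**.

Kong, Y., Li, D., Fan, Y. and Lv, J. (2017), "Interaction pursuit in high-dimensional multi-response regression via distance correlation," *Annals of Statistics*, **45**, 897–922.

Li, R., Zhong, W. and Zhu, L. (2012), "Feature screening via distance correlation learning," *Journal of the American Statistical Association*, **107**, 1129–1139.

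Majdoddin, R. (2026), "Lowered crossover points of Anthropic's subexponential 3-SAT algorithm," arXiv:2610.41622.

Nešetřil, J. and Poljak, S. (1985), "On the complexity of the subgraph problem," *Commentationes Mathematicae Universitatis Carolinae*, **26**, 415–419.

OpenAI (2026), "An upper bound of 9/4 for the matrix multiplication exponent," preprint, github.com/openai/math.

Pan, V. Ya. (1978), "Strassen's algorithm is not optimal," *IEEE Symposium on Foundations of Computer Science*.

Trevisan, L., Tulsiani, M. and Vadhan, S. (2009), "Regularity, boosting, and efficiently simulating every high-entropy distribution," *IEEE Conference on Computational Complexity*.

Valiant, G. (2015), "Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem," *Journal of the ACM*, **62**.

Vardi, G. (2026), "Hardness of learning juntas and decision trees from subexponential LWE," arXiv:2611.41514.

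Zhong, W. and Zhu, L. (2015), "An iterative approach to distance correlation-based sure independence screening," *Journal of Statistical Computation and Simulation*, **85**, 2331–2345.
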